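\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem{ex}[prop]{Example}
\DeclareMathOperator{\ogw}{OGW}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PD}{PD}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\m}{\mathfrak m}
\newcommand{\s}{\mathfrak s}
\newcommand{\kk}{\mathbf k}
\newcommand{\vt}{\vartheta}
\newcommand{\Hh}{\widetilde H}

\begin{document}
\title{Point-like boundary constraints in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define open Gromov--Witten invariants that count curves of any genus, with any number of boundary components and with point constraints on the boundary, for a relatively spin Lagrangian rational cohomology sphere of any dimension in a closed symplectic manifold. In this generality, numerical invariants were previously available only for disks. We prove the unit, divisor and deformation axioms. In odd dimensions we recover the disk invariants of Solomon and Tukachinsky. In even dimensions we compute the invariants with one boundary constraint, in every genus, in terms of closed invariants.

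The invariants are finite sums over graphs. A Chern--Simons propagator deforms the matching condition at a boundary node until one branch of the node is unconstrained. A second kind of edge then removes that branch gradually from the perturbation of the Cauchy--Riemann equation. Neither a symmetry nor a framing of the Lagrangian is needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Overview}
Let $L$ be a Lagrangian submanifold of a closed symplectic manifold $X$. Open Gromov--Witten theory asks for counts of $J$-holomorphic curves with boundary on $L$, of a given topological type and degree, that do not depend on $J$. The moduli spaces have boundary of codimension one, so the naive counts jump. Solomon and Tukachinsky~\cite{ST2} overcame this for disks when $L$ is a rational cohomology sphere. They found a canonical family of bounding chains that imposes point constraints and cancels disk bubbling at the same time. This paper defines the corresponding invariants for surfaces of every topological type.

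A bounding chain cannot cancel a node that fails to disconnect the curve. Such nodes also bring two requirements into conflict. To glue two boundary points of one curve, the evaluation maps should be jointly submersive. So the perturbation of the Cauchy--Riemann equation has to depend on the marked points, even on constant disks. But the argument of~\cite{ST2} rests on the strict unit of the Fukaya algebra, which comes from perturbations that do not depend on the marked points.

We meet the two requirements one after the other. Let $\vt$ be a volume form on $L$ of integral one. Since $L$ is a rational cohomology sphere, the diagonal of $L\times L$ is cohomologous to $\vt\otimes1\pm1\otimes\vt$. Thus the matching condition at a boundary node can be deformed until one branch carries a point constraint and the other carries none. We continue the deformation by turning off the dependence of the perturbation on the second branch. At the end, that branch moves freely and the contribution vanishes. Attaching this deformation to every boundary face of the moduli space produces a cycle, and the invariants are its periods.

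\subsection{Statement of results}
\subsubsection{The invariants}
Throughout, $(X,\omega)$ is a closed connected symplectic manifold of dimension $2n>0$, and $L\subset X$ is a closed Lagrangian submanifold with a relative spin structure $\s$ such that
\[
H^*(L;\R)\simeq H^*(S^n;\R).
\]
Let $\mu$ be the Maslov index and $w_\s\in H^2(X;\Z/2)$ the background class of $\s$. As in~\cite{ST2}, interior constraints belong to $\Hh^*(X,L)=\R\cdot1\oplus H^{>0}(X,L;\R)$.

Fix $g\ge0$, a class $0\ne\beta\in H_2(X,L;\Z)$, and $\kk=(k_1,\ldots,k_h)$ with $h\ge1$. We assume one of the following.
\begin{itemize}
\item[(A)] $k_i\ge1$ for all $i$.
\item[(B)] $k_i\ge0$ for all $i$, and a class $C\in H_{n+1}(X,L;\R)$ with $\partial C=[L]$ is given.
\end{itemize}
In case (B), the self-intersection number of $L$ vanishes, so $n$ is odd.

Consider stable maps of degree $\beta$ from a surface of genus $g$ with $l$ interior marked points and $h$ boundary circles, the $i$-th of which carries $k_i$ cyclically ordered marked points. Circles without marked points are not labelled. Definition~\ref{df:ogw} associates to $A_1,\ldots,A_l\in\Hh^*(X,L)$ a finite sum over graphs,
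\[
\ogw_{g,\beta,\kk}(A_1,\ldots,A_l)=\sum_\Gamma\frac1{|\Aut\Gamma|}\int_{W_\Gamma}\xi_\Gamma\ \in\R.
\]
The leading term is the virtual count of such maps with interior points constrained by the $A_j$ and boundary points constrained by $\vt$. The remaining terms correspond to corners of the moduli space.

\begin{thm}[Invariance]\label{thm:inv}
The multilinear map $\ogw_{g,\beta,\kk}:\Hh^*(X,L)^{\otimes l}\to\R$ is independent of the $\omega$-tame almost complex structure and of all auxiliary choices. In case \textup{(A)} it depends only on $(X,\omega,L,\s)$. In case \textup{(B)} it depends only on $(X,\omega,L,\s,C)$.
\end{thm}

\begin{thm}[Axioms]\label{thm:ax}
Write $k=\sum k_i$.
\begin{enumerate}
\item \textup{(Degree)} $\ogw_{g,\beta,\kk}(A_1,\ldots,A_l)=0$ unless
\[
(n-3)(2-2g-h)+\mu(\beta)+k+2l=kn+\sum_j\deg A_j.
\]
\item \textup{(Symmetry)} The map $\ogw_{g,\beta,\kk}$ is graded symmetric.
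\item \textup{(Unit)} $\ogw_{g,\beta,\kk}(A_1,\ldots,A_{l-1},1)=0$.
\item \textup{(Divisor)} If $\deg A_l=2$, then
\[
\ogw_{g,\beta,\kk}(A_1,\ldots,A_l)=\int_\beta A_l\cdot\ogw_{g,\beta,\kk}(A_1,\ldots,A_{l-1}).
\]
\item \textup{(Deformation invariance)} The invariants are constant along any path of symplectic forms for which $L$ is Lagrangian.
\end{enumerate}
\end{thm}

\subsubsection{Comparison with other invariants}
Let $\ogw^{ST}_{\beta,k}$ denote the disk invariants of~\cite{ST2}, with degrees taken in $H_2(X,L;\Z)$.

\begin{thm}[Comparison with the disk invariants]\label{thm:disk}
Suppose $n$ is odd. As in~\cite{ST2}, suppose there is a $J$ for which all stable disks are regular and evaluation at one boundary point is a submersion. Then for $k\ge1$,
\[
\ogw^{ST}_{\beta,k}=\pm(k-1)!\,\ogw_{0,\beta,(k)},
\]
with a sign that depends only on $n$ and $k$.
\end{thm}

\begin{thm}[Comparison with closed invariants]\label{thm:closed}
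Suppose $n$ is even, and choose $\eta\in H^n(X;\R)$ with $\int_L\eta=1$. Then for every $g\ge0$,
\[
\ogw_{g,\beta,(1)}(A_1,\ldots,A_l)=\pm\sum_{\hat\beta}(-1)^{w_\s(\hat\beta)}\GW_{g,\hat\beta}\big(\PD[L],\eta,A_1,\ldots,A_l\big).
\]
The sum is over the classes $\hat\beta\in H_2(X;\Z)$ that map to $\beta$, and the sign depends only on $n$.
\end{thm}

A class $\eta$ exists because $[L]\cdot[L]=\pm2$. The corresponding formula for disks is due to Solomon and Tukachinsky~\cite{ST3}.

\begin{ex}
Let $X=\C P^1\times\C P^1$ with factors of equal area, and let $L$ be the antidiagonal sphere with its spin structure. The bidegree $(a,b)$ maps to $a+b\in H_2(X,L;\Z)\simeq\Z$. Theorem~\ref{thm:closed} gives
\[
\ogw_{g,d,(1)}\big(pt^{\otimes(2d+g-1)}\big)=\pm\frac12\sum_{a+b=d}(a-b)^2N^g_{a,b}.
\]
Here $N^g_{a,b}$ is the number of irreducible curves of genus $g$ and bidegree $(a,b)$ through $2d+g-1$ general points~\cite{Vakil}. Since $N^g_{2,b}>0$ for $b\ge g+1$, the invariant is non-zero for every $g$ and every $d\ge g+5$.
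\end{ex}

\subsection{Context}
\subsubsection{Disks}
The invariants of~\cite{ST2} build on the bounding chains of Fukaya--Oh--Ohta--Ono~\cite{FOOO} and on Fukaya's superpotential for Calabi--Yau threefolds~\cite{Fukaya}. Hirschi and Hugtenburg~\cite{HH3} removed the regularity assumptions and proved the axioms in general. The use of a chain bounding $L$ to cancel collapsing circles is familiar from this setting; see~\cite{Fukaya,ST3}.

\subsubsection{Higher genus}
Invariants of all genera were defined by Liu~\cite{Liu} in the presence of a circle action, and by Georgieva and Zinger~\cite{GZ} for real curves. Without a symmetry, the numerical and skein-valued counts known to us concern dimension three. Iacovino~\cite{Iacovino} uses linking numbers, and Ekholm and Shende~\cite{ES} count curves in the skein module. Shende and Zhang~\cite{SZ} show that the Conway specialization needs neither a $4$-chain nor a vector field, which parallels case~(A).

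In arbitrary dimension, Cieliebak--Fukaya--Latschev~\cite{CFL} proposed an algebraic structure for curves of all genera. Hirschi and Hugtenburg~\cite{HH1,HH2} constructed compatible global Kuranishi charts and an open-closed field theory. In~\cite{HH1} they leave open the extraction of higher genus invariants. They also mention a string-valued construction, and work in progress of Kedar and Solomon on numerical invariants, neither of which we have seen.

\subsubsection{The present work}
That Chern--Simons graphs should correct counts of bordered curves is Witten's idea~\cite{Witten}. We use the propagator of Axelrod--Singer~\cite{AS}, whose side conditions are exploited by Cattaneo--Mnev~\cite{CM}. Our local obstruction data follow Fukaya--Ono~\cite{FO} and Pardon~\cite{Pardon}. Outer collars appear in~\cite{FOOObook}, and interpolation between independent choices of data over a collar appears in~\cite{HH1}. Our soft points are a form of the homotopy unit of~\cite[Section~7.3]{FOOO}, and their weights behave like the edge lengths of Boardman--Vogt~\cite{BV}. The new ingredients are the unit edges of Section~\ref{ss:graphs} and the perturbation~\eqref{eq:main}, which is compatible both with cutting arbitrary real nodes and with forgetting soft points.

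We take two things from the theory of Kuranishi structures and do not reprove them: smooth gluing, stated as Proposition~\ref{pr:glue}, and integration of differential forms. We do not treat degree zero, and we do not compare our invariants with the skein-valued counts.

\subsection{Outline}
Section~\ref{s:chains} constructs a virtual chain for each topological type and describes its boundary. Section~\ref{s:graphs} assembles these chains into graph sums. Section~\ref{s:ogw} proves Theorems~\ref{thm:inv}--\ref{thm:closed}.

\subsection{General notation}
We work over a base $B$ that is either a point or $[0,1]$ with coordinate $\tau$. In the second case we are given $(\omega_\tau,J_\tau)$, constant near the ends. Moduli spaces are then parameterized by $B$, products are taken over $B$, and evaluation maps record $\tau$.

The normal space $N$ of an oriented submanifold $Y\subset Z$ is oriented by $N\oplus TY=TZ$. The current $\delta_Y$ is defined by $\int_Z\delta_Y\wedge\phi=\int_Y\phi$. For the diagonal of $L\times L$ we write $\delta$. Boundaries are oriented with the outward normal first.

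\section{Virtual chains}\label{s:chains}
\subsection{Moduli spaces}
A \textbf{type} $v$ is a compact connected oriented surface, possibly closed, with finitely many labelled marked points and a degree $\beta_v\in H_2(X,L;\Z)$. Each boundary marked point is either \textbf{ordinary} or \textbf{soft}. Each interior marked point is either a \textbf{bulk point} or a \textbf{puncture}. Bulk points will carry the constraints $A_j$. A puncture stands for an unmarked boundary circle, and to \textbf{open} it is to replace it with such a circle.

Let $\M_v$ be the moduli space of $J$-holomorphic stable maps of type $v$. It is compact and Hausdorff~\cite{Liu}, of virtual dimension
\begin{equation}\label{eq:dim}
(n-3)\chi+\mu(\beta_v)+\#\{\text{boundary points}\}+2\,\#\{\text{interior points}\},
\end{equation}
where $\chi$ is the Euler characteristic of the surface. Interior nodes occur in codimension two. Boundary nodes and collapsed unmarked circles occur in codimension one, and we call them \textbf{real nodes}. \textbf{Cutting} a boundary node produces two boundary points. Cutting a collapsed circle produces a puncture.

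\begin{dfn}
A type is \textbf{null} if it has degree zero, has no ordinary points, and is an annulus once its punctures are opened. A type is \textbf{allowed} if it is not null and has either non-zero degree or a boundary marked point. A \textbf{strip} is a disk of degree zero with no punctures and exactly two ordinary points. It may have soft points and bulk points.
\end{dfn}

\subsection{Obstruction data}
A \textbf{reduced type} is a type with only ordinary points and punctures, whose labels have been forgotten. A \textbf{local datum} $\alpha$ for a reduced type consists of:
\begin{itemize}
\item a compact submanifold with boundary $D\subset X\setminus L$ of codimension two;
\item a chart $U/G$ of the moduli space of stable domains with some additional unlabelled interior points, with universal curve $\mathcal C\to U$;
\item a faithful unitary representation $E_\alpha$ of the finite group $G$;
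\item an equivariant real linear map $\lambda_\alpha$ from $E_\alpha$ to fiberwise one-forms on $\mathcal C$ with values in vector fields on $X$, supported away from the nodes, punctures and boundary.
\end{itemize}
The datum is \textbf{defined} at a map $(\Sigma,u)$ if $u$ meets $D$ transversally, away from $\partial D$ and the special points of $\Sigma$, and $(\Sigma,u^{-1}(D))$ is a fiber of $\mathcal C$. Such an identification with a fiber is unique up to $G$. Taking $(0,1)$-parts, we obtain $\lambda_\alpha(\nu)\in\Omega^{0,1}(\Sigma,u^*TX)$ for $\nu\in E_\alpha$.

Where $\alpha$ is defined, consider the functions
\begin{equation}\label{eq:fn}
(\Sigma,u)\longmapsto\int_\Sigma\kappa(z,u(z)),
\end{equation}
where $\kappa$ is an invariant fiberwise two-form on $\mathcal C$ that depends smoothly on a point of $X$ and vanishes near the nodes. Let $O$ be an open subset of the moduli space on whose closure $\alpha$ is defined. Let $f$ be a finite list of functions~\eqref{eq:fn}, together with $\tau$, and let $\varphi\ge0$ be a smooth function vanishing near $f(\partial O)$. The associated \textbf{cutoff} $\rho_\alpha$ equals $\varphi\circ f$ on maps near $\overline O$, and equals zero on maps near the rest of the moduli space. Its support is the compact set $\overline O\cap f^{-1}(\operatorname{supp}\varphi)\subset O$.

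\begin{dfn}
A \textbf{system of data} assigns to each reduced type finitely many local data with cutoffs, such that the following holds at every holomorphic map $x=(\Sigma,u)$.
\begin{itemize}
\item[(R)] The operator $D_u+\sum_{\rho_\alpha(x)>0}\lambda_\alpha$ is surjective, even when the linearized operator $D_u$ is restricted to vector fields that vanish at all marked points.
\end{itemize}
No compatibility between different types is required.
\end{dfn}

\begin{lm}\label{lm:data}
Systems of data exist. Any two systems, for $J_0$ and $J_1$, extend to a system over $[0,1]$.
\end{lm}
\begin{proof}
Given $x$, Sard's theorem provides $D$ such that $u^{-1}(D)$ stabilizes the domain as required; see~\cite[Section~9.2]{Pardon}. The restricted operator $D_u:W^{1,p}\to L^p$ is Fredholm, and forms supported away from the special points and the boundary are dense in $L^p$. So finitely many such forms span a complement to its image. Extend them over $\mathcal C\times X$, and take one copy of $\C[G]$ for each. This gives a datum for which surjectivity holds at $x$, and hence nearby.

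The functions~\eqref{eq:fn} determine the graph of $u$ up to $G$, so they separate points. Since $\partial O$ is compact, any small neighborhood $O$ of $x$ supports a cutoff that is positive at $x$. The first claim follows by compactness. For the second, multiply the given cutoffs by functions of $\tau$ supported near the ends. Cover the rest using cutoffs that vanish near $\partial B$.
\end{proof}

\subsection{Construction}
Fix a system of data and an allowed type $v$.

\subsubsection{Cells and pieces}
Consider stable maps of type $v$ in which some of the real nodes have been \textbf{selected}. Let $F$ be the set of selected nodes and soft points, and give each $f\in F$ a \textbf{weight} $r_f\in[0,1]$. The space of all such objects is $\M_v\times[0,1]^{\text{soft points}}$ with an outer collar attached.

We divide this space into \textbf{cells} $\M_\sigma\times\Delta_\sigma$. The index $\sigma$ records a total order on $F$ and the combinatorial type of the curve cut along the selected nodes. The space $\M_\sigma$ is the corresponding compact moduli space, in which further nodes may occur. The simplex $\Delta_\sigma\subset[0,1]^F$ consists of the weights that respect the order.

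Let $t\in(0,1)$. Cut the selected nodes of weight greater than $t$, and call the resulting connected components \textbf{$t$-blocks}. The \textbf{kept points} are the ordinary points, the punctures, the points created by cutting, and the soft points of weight greater than $t$. Forget all other marked points and regard the kept boundary points as ordinary. A block is \textbf{trivial} if it then has no stable model. Otherwise, its stabilization is a stable map of reduced type, called a \textbf{piece}.

A trivial block is a constant disk with no punctures and at most two kept points. Indeed, any other unstable block has no kept boundary point, so it is the whole curve. It is then closed or null, contrary to the assumption that $v$ is allowed.

Blocks for different values of $t$ give the \textbf{same} piece if the same irreducible components survive, with the same nodes and marked points.

\begin{lm}\label{lm:same}
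Let $t<t'$, and let $Q$ be a non-trivial $t$-block contained in a $t'$-block $Q'$. They give the same piece if and only if the following holds: $Q'$ is obtained by attaching nodal disks of degree zero at some kept boundary points of $Q$; each attached disk has exactly one kept point, which lies on its boundary; and the other kept points of $Q$ remain kept.
\end{lm}
\begin{proof}
Such disks are contracted by stabilization, so the condition is sufficient. Conversely, suppose the pieces are the same. Then every component of $Q'$ outside $Q$ is contracted. So $Q'$ arises from $Q$ by forgetting soft points, turning punctures into collapsed circles, joining pairs of kept points directly or through constant disks, and attaching constant disks with at most one kept boundary point. Each of these operations lowers the number of kept points, except for the one in the statement.
\end{proof}

The condition in Lemma~\ref{lm:same} is topological. So the pieces of a cell are indexed by a fixed finite set, and distinct pieces remain distinct when the curve acquires more nodes. For a piece $Q$, let $p_Q(r)$ be the measure of the set of $t$ for which $Q$ occurs. It is an affine function on $\Delta_\sigma$.

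\subsubsection{The equation}
For each piece $Q$ and each datum $\alpha$ of its reduced type, introduce a variable $\nu_{Q,\alpha}\in E_\alpha$. Distinct pieces have independent variables, even if they have equal types. We consider
\begin{equation}\label{eq:main}
\bar\partial_Ju+\sum_{Q,\alpha}p_Q(r)\,\rho_\alpha(Q)\,\lambda_\alpha(\nu_{Q,\alpha})=0.
\end{equation}
Here $u$ is near $\M_\sigma$, the selected nodes are not smoothed, and the usual matching conditions hold at all nodes. The terms for $Q$ are computed from the stabilized domain and the restriction of $u$ to the surviving components, and they vanish on the other components. They make sense even when $u$ is not constant on a contracted component.

\begin{lm}[Regularity]\label{lm:reg}
At every point of a cell, the linearization of~\eqref{eq:main} in $(u,\nu)$ at $\nu=0$ is surjective. Unless $v$ is a strip, it remains surjective on vector fields that vanish at all ordinary points and punctures. For a strip, it remains surjective on vector fields that vanish at either one of the two ordinary points.
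\end{lm}
\begin{proof}
Choose $t$ different from all the weights. Then $p_Q>0$ for the pieces of the $t$-blocks. Fix a right-hand side for the linear equation. By (R), we can solve it on each piece with zero values at the marked points. After subtracting a smooth vector field, we can also prescribe arbitrary values there and arbitrary failures of the matching conditions at nodes. The contracted parts of a block are constant trees of disks and spheres. On each of them the equation is solvable, uniquely up to a constant. Hence it is solvable on each non-trivial block, with arbitrary values at the kept points.

The trivial blocks are joined to each other in chains. No chain is closed, since $v$ is not null. So on each chain we can solve the equation with a prescribed value at one boundary point. Solve first on the chains, and then on the non-trivial blocks with matching values. A chain contains two ordinary points only if it is the whole curve, that is, only if $v$ is a strip.
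\end{proof}

The following is the gluing theorem on which smooth Kuranishi structures are based. See~\cite[Chapters~3--8]{FOOOexp} for the estimates, and~\cite[Part~4]{FOOOtech} and~\cite{FOOOcon} for several nodes and several obstruction spaces. The gluing takes place at the nodes and does not depend on the topology of the rest of the curve; compare~\cite{Liu}. A collapsed circle is treated as a constant disk attached at an interior node, modulo rotation~\cite[Section~7.4.1]{FOOO}.

\begin{prop}[Smooth gluing]\label{pr:glue}
Let $x\in\M_\sigma$. Let $I$ be a finite set of pairs $i=(Q,\alpha)$ such that $\alpha$ is defined at the piece $Q$ of $x$, and suppose $D_u+\sum_{I}\lambda_i$ is surjective. Then the solutions near $(x,0)$ of
\[
\bar\partial_Ju+\sum_{i\in I}\lambda_i(\nu'_i)=0
\]
form a smooth orbifold with corners, in which $\tau$ and suitable gluing parameters for the unselected nodes are part of a coordinate system. The $\nu'_i$, the evaluation maps and the functions~\eqref{eq:fn} are smooth. The smooth structures are compatible with changing $x$, with shrinking $I$ while surjectivity persists, and with the description of the corners as fiber products.
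\end{prop}

\begin{rem}
The terms $\lambda_i$ vanish near the nodes of $x$, with one exception. A tree of constant spheres carrying only bulk points may be attached inside their support. No gluing is needed there. The equation does not involve these bulk points, so the solution space is locally a bundle of compactified configuration spaces over the solution space in which they are omitted.
\end{rem}

\subsubsection{Integration}
Given $(x,r)$, let $I$ consist of the pairs $(Q,\alpha)$ for which the piece $Q$ of $x$ lies in the support of $\rho_\alpha$. By Lemma~\ref{lm:reg}, the smooth equations $\nu'_i=p_Q\rho_\alpha\nu_i$ are transverse. So the solutions of~\eqref{eq:main} near $(x,r,0)$ form an orbifold with corners. On overlaps, these orbifolds differ only by variables $\nu_i$ that do not occur in the equation.

For each $\alpha$, choose an invariant top-degree form $\Theta_\alpha$ on $E_\alpha$ with integral one and small support. Let $\phi$ be a form pulled back by evaluation maps. Using a partition of unity, integrate $\phi\wedge\bigwedge_I\Theta_\alpha(\nu_i)$ over the local solution spaces, and sum over the cells. Variables that do not occur in the equation integrate to one. We denote the result by $\int_{W_v}\phi$ and call $W_v$ the \textbf{virtual chain} of $v$. Its dimension is~\eqref{eq:dim} plus the number of soft points plus $\dim B$. Orientations are fixed in Section~\ref{ss:or}.

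In the language of~\cite{FOOObook}, Proposition~\ref{pr:glue} gives a Kuranishi structure on each cell, with Kuranishi map $\nu'$. The equations $\nu'_i=p_Q\rho_\alpha\nu_i$ and the forms $\Theta_\alpha$ give a transversal CF-perturbation. By~\cite[Chapters~7--10]{FOOObook}, the following hold when the supports of the $\Theta_\alpha$ are small enough. The integral is independent of the partition of unity and obeys Stokes' theorem. Push-forward along an evaluation map that is submersive on all corner strata yields a smooth form. Transverse fiber products correspond to composition of push-forwards.

Only finitely many types enter any one computation. We always take the supports small enough for these types. The required bound does not otherwise depend on the $\Theta_\alpha$.

\subsection{Properties}
\begin{prop}[Boundary]\label{pr:bd}
Apart from the fibers over $\partial B$, the boundary of $W_v$ consists of the following faces.
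\begin{enumerate}
\item A selected node has weight one. This face is obtained from the product of the virtual chains of the cut curve by imposing the matching condition. That is, the two new ordinary points map to the diagonal, or the new puncture maps to $L$.
\item A soft point has weight one. This face is the virtual chain of the type in which that point is ordinary.
\item A soft point has weight zero.
\end{enumerate}
\end{prop}
\begin{proof}
A wall $r_f=r_{f'}$ bounds two cells, and the two equations agree on it, so the walls cancel. A selected node of weight zero is never cut. By Lemma~\ref{lm:same}, the pieces are then the same as if the node were not selected. So these faces cancel the faces where an unselected real node occurs.

A node of weight one is cut for every $t$. The pieces and the functions $p_Q$ are then those of the cut curve, whose components have allowed types and independent variables. This gives~(1). A soft point of weight one is kept for every $t$, which gives~(2).
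\end{proof}

\begin{prop}[Forgetting]\label{pr:forget}
Let $z$ be a soft point, and let $\phi$ be pulled back by evaluation at points that are not soft. The integral of $\phi$ over the face $r_z=0$ vanishes, unless $v$ is a disk of degree zero whose marked points are $z$ and either two ordinary points or one bulk point. In these two cases the face is the space $L\times B$ of constant maps.
\end{prop}
\begin{proof}
Curves with unselected nodes have measure zero, so we ignore them. It suffices to find at each point of the face a non-zero tangent vector along which $\nu$ and the evaluation maps in question are constant. The top-degree integrand then vanishes pointwise.

On this face $z$ is never kept, so it does not occur in~\eqref{eq:main}. If the component $\Sigma_z$ containing $z$ is stable as a map without $z$, then moving $z$ gives the required vector.

Otherwise, $\Sigma_z$ has degree zero. If $z$ is its only special boundary point, then $\Sigma_z$ is the whole curve. As $v$ is not null, it is a disk with one bulk point. The remaining possibility is a disk whose special points are $z$ and two more boundary points $y_1,y_2$. These are not the two branches of one node, again because $v$ is not null. If both are ordinary, we are in an exceptional case.

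If not, assign weight one to ordinary points, and label so that $r_{y_1}<r_{y_2}$ in the interior of the face. Consider values of $t$ just below and just above $r_{y_1}$. For both, $y_2$ is kept. If $y_1$ is soft, then $\Sigma_z$ is a trivial block for both values. If $y_1$ is a node, then $\Sigma_z$ is a trivial block for the smaller value, and for the larger value it is attached to its neighbor as a disk with one kept point. In either case the two values of $t$ give the same pieces. Thus~\eqref{eq:main} is independent of $r_{y_1}$, and $\partial/\partial r_{y_1}$ is the required vector.

In the two exceptional cases there are no pieces, so the equation is not perturbed.
\end{proof}

\section{Graph sums}\label{s:graphs}
\subsection{Propagators}
Choose a metric on $L$. Let $\vt$ be the harmonic volume form of integral one, let $\pi$ be the harmonic projection, and let $H$ be $d^*$ composed with the Green operator. Then $dH+Hd=1-\pi$ and
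\begin{equation}\label{eq:side}
H(1)=0,\qquad H(\vt)=0,\qquad H\circ H=0,\qquad\vt\wedge\vt=0.
\end{equation}
The \textbf{propagator} $P$ is the Schwartz kernel of $H$, a current of degree $n-1$ on $L\times L$. The harmonic forms are spanned by $1$ and $\vt$. So, with the appropriate sign convention for kernels,
\begin{equation}\label{eq:dP}
dP=\delta-\vt_1-(-1)^n\vt_2,
\end{equation}
where $\vt_i$ is pulled back from the $i$-th factor. Since $H$ is graded self-adjoint for the Poincar\'e pairing, exchanging the factors multiplies $P$ by $(-1)^n$.

\begin{lm}\label{lm:prop}
The data $(\vt,H,P)$ of two metrics extend to data over $[0,1]$ with the same properties, where $\vt$ is closed and $H$ is linear over the forms on $[0,1]$.
\end{lm}
\begin{proof}
Join the metrics by a path, let $H,\vt$ be the fiberwise data, and write $d=d_L+d_B$. Apply the homological perturbation lemma to the perturbation $d_B$. The series terminate because $d\tau\wedge d\tau=0$, and give
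\[
\tilde H=H-Hd_BH,\qquad\tilde\vt=\vt-Hd_B\vt.
\]
The form $\tilde\vt$ is closed, the first three identities in~\eqref{eq:side} hold, and $\tilde\pi=1-d\tilde H-\tilde Hd$ is a projection onto the span of $1$ and $\tilde\vt$. The last identity holds by parity for odd $n$ and by degree for even $n$.

Since $H^2=0$, the operator $\tilde H$ takes no $\tau$-derivative of its argument. The fiberwise pairing vanishes on the image of $H$, and $d_B$ obeys the same Leibniz rule as $d_L$. So $Hd_BH$ has the same symmetry as $Hd_LH=H$. Hence $\tilde H$ and $\tilde\pi$ are self-adjoint, and~\eqref{eq:dP} follows.
\end{proof}

In case (B), let $\zeta=\pm\delta_C$ be the current of a chain representing $C$, with the sign chosen so that $d\zeta=\delta_L$. Two representatives give currents that differ by an exact current.

\subsection{Graphs}\label{ss:graphs}
A \textbf{graph} $\Gamma$ is a finite connected collection of types, called vertices, joined by edges of two kinds.
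\begin{itemize}
\item A \textbf{propagator edge} joins two ordinary points.
\item A \textbf{unit edge} goes from an ordinary point to a soft point.
\end{itemize}
Both ends of an edge may lie on one vertex. Each soft point lies on exactly one edge, and each ordinary point on at most one. Ordinary points on no edge are \textbf{external}.

The \textbf{smoothing} of $\Gamma$ is the type obtained by identifying the ends of each edge, smoothing the resulting nodes, opening the punctures, and adding the degrees. Isomorphisms of graphs fix the labels of external points and bulk points. They may permute vertices, ends of edges and punctures.

A \textbf{cluster} is a connected component of the graph with its unit edges deleted. The ends of the deleted edges remain as marked points. A graph is \textbf{admissible} if no cluster has a null smoothing. If an admissible graph has non-zero total degree, all its vertices are allowed, and we set
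\[
W_\Gamma=\prod_vW_v.
\]
No matching conditions are imposed along the edges.

\subsection{Orientations}\label{ss:or}
Apart from the complex spaces $E_\alpha$, the weights of soft points, and $B$, the orientation line of $W_v$ is that of the index of $D_u$ plus the virtual tangent space to the moduli of domains. The weight of a selected node replaces its gluing parameter, with the opposite sign. We put $B$ last.

This line is defined for any \textbf{linear datum}: a nodal marked curve, a bundle pair $(E,E_\R)$ of rank $n$ with $E_\R$ oriented, an oriented real bundle $V$ of rank at least two, and a spin structure on $E_\R\oplus V$ along the boundary. A map gives a linear datum by pulling back $TX$, $TL$ and $\s$. We orient the lines for all linear data at once, and keep the notation $TW_\Gamma$.

For a graph without edges or punctures, use the standard rule~\cite[Chapter~8]{FOOO}, \cite{CZ}. Namely, trivialize $V$, stably trivialize $E_\R$ by the spin structure, and pinch off a disk along each boundary circle. The closed part has the complex orientation. The $i$-th disk contributes $\R^n\oplus\R^{k_i}\ominus\R$, from constant sections, marked points and rotations. Take these contributions in the order of $i$. In case (B), unmarked circles contribute spaces of even dimension, so their order is immaterial. The orientation extends by continuity to nodal curves.

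For a general graph, order the edges and punctures, direct the propagator edges, and proceed by induction. Let $e$ be the first item in the order.

If $e$ is a propagator edge, let $\Gamma/e$ be the graph obtained by smoothing $e$. Choose oriented isomorphisms between the fibers of $E_\R$, and between those of $V$, at the two ends, together with a spin lift. This turns a linear datum for $\Gamma$ into one for $\Gamma/e$ with a boundary node. Let $N_e$ be the normal space to the resulting diagonal.

If $e$ is a puncture, let $\Gamma/e$ be obtained by opening it. Choose an oriented maximal totally real subspace in the fiber of $E$, with normal space $N_e$. With the constant spin structure, this gives a linear datum for $\Gamma/e$ with a collapsed circle.

In both cases the choices form a connected space. Let $\R_e$ be the line of the gluing parameter, directed toward smooth curves. The matching condition identifies the orientation lines of the two sides of
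\begin{equation}\label{eq:or}
\R_e\oplus TW_\Gamma=N_e\oplus TW_{\Gamma/e},
\end{equation}
and we orient $W_\Gamma$ so that they agree.

If $e$ is a unit edge with soft end $z$, let $\Gamma'$ be the graph in which $e$ is a propagator edge with the same direction. We set
\begin{equation}\label{eq:orU}
TW_\Gamma=\R\,\partial_{r_z}\oplus TW_{\Gamma'}.
\end{equation}
Changing the order changes the orientation by the Koszul sign, where propagator edges and punctures have degree $n-1$ and unit edges have degree $n$. Reversing a propagator edge changes it by $(-1)^n$.

\subsection{Definition of the invariants}
Represent each homogeneous $A_j$ by a closed form $\gamma_j$ that is either constant or vanishes near $L$. Define $\xi_e$ to be the pull-back of $P$ for a propagator edge, of $\zeta$ for a puncture, and of $\vt$ by the ordinary end for a unit edge. Set
\[
\xi_\Gamma=\bigwedge_e\xi_e\wedge\bigwedge_{x\text{ external}}ev_x^*\vt\wedge\bigwedge_{j=1}^lev_j^*\gamma_j.
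\]

The integral $\int_{W_\Gamma}\xi_\Gamma$ makes sense although $P$ and $\zeta$ are currents. Indeed, push forward the forms $\gamma_j$ from each $W_v$ by evaluation at the ordinary points and punctures. By Lemma~\ref{lm:reg}, the result is smooth unless $v$ is a strip. For a strip, it is the kernel of an operator that preserves smooth forms, as does its transpose. The operator $H$ has the same property. A closed chain of strips and propagator edges would be a null cluster. So every maximal chain is a composition of such operators, whose ends are paired with smooth forms. The same argument applies with $\delta$ in place of $P$, and shows that the integrals are limits of integrals in which the currents are mollified. In particular, Stokes' theorem applies.

By Section~\ref{ss:or}, the integral is independent of the order and directions chosen. Also, $\dim W_\Gamma-\deg\xi_\Gamma$ depends only on the smoothing of $\Gamma$ and the degrees of the constraints.

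\begin{dfn}\label{df:ogw}
Let $B$ be a point. Set
\[
\ogw_{g,\beta,\kk}(A_1,\ldots,A_l)=\sum_\Gamma\frac1{|\Aut\Gamma|}\int_{W_\Gamma}\xi_\Gamma.
\]
The sum is over isomorphism classes of admissible graphs whose smoothing has genus $g$, degree $\beta$, $l$ bulk points, and boundary circles with $k_1,\ldots,k_h$ external points in the prescribed cyclic order.
\end{dfn}

By Gromov compactness and stability, only finitely many of these graphs have all $\M_v$ non-empty. In case (A) none of them has a puncture.

\section{Open Gromov--Witten invariants}\label{s:ogw}
\subsection{Invariance}
The next lemma shows that omitting null clusters creates no boundary terms.

\begin{lm}\label{lm:null}
Let $K$ be a cluster of degree zero. Place the following forms at the ordinary points of its smoothing.
\begin{enumerate}
\item The smoothing is an annulus with one ordinary point, carrying $1$.
\item The smoothing is a disk with two ordinary points, carrying $\vt$ and $1$.
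\item The smoothing is a disk with one ordinary point, carrying $1$.
\end{enumerate}
In each case, the push-forward to $B$ of the integrand of $K$ vanishes.
\end{lm}
\begin{proof}
The vertices of $K$ map to a small neighborhood of $L$. So we may assume that all its bulk points carry constants. Let $m$ be the number of its soft points and bulk points. By~\eqref{eq:dim}, the push-forward has degree $-1-2m$, $1-2m$ and $2-n-2m$ respectively. Stability forces $m\ge1$ in the last two cases. So the degree is negative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Join two sets of choices by a family over $B=[0,1]$, using Lemmas~\ref{lm:data} and~\ref{lm:prop}. Two choices of the forms $\Theta_\alpha$ are treated as two copies of one system of data. Representatives $\gamma_j$ and $\gamma_j+d\upsilon$ are joined by $\gamma_j+d(\tau\upsilon)$, where $\upsilon$ vanishes near $L$. The currents $\zeta$ are joined in the same way. Stokes' theorem gives
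\begin{equation}\label{eq:stokes}
0=\sum_\Gamma\frac{(-1)^{\dim W_\Gamma}}{|\Aut\Gamma|}\Big(\int_{W_\Gamma}d\xi_\Gamma-\int_{\partial W_\Gamma}\xi_\Gamma\Big).
\end{equation}
Since $B$ is last in the orientation, the fibers over $\partial B$ contribute the difference between the two values of $\ogw_{g,\beta,\kk}$. We show that the other terms add up to zero. The weighted sum is an integral over the groupoid of graphs, so terms matched by an equivalence of groupoids have equal multiplicities. In each step we put the relevant edge or puncture first.

\emph{Step 1: Nodes of weight one.}
Consider a face of $W_\Gamma$ on which a boundary node has weight one. Cut the node and join its branches by a propagator edge $e$. This gives a graph $\Gamma'$ with $\Gamma'/e=\Gamma$. Every graph with a distinguished propagator edge arises in this way. The clusters of $\Gamma$ and $\Gamma'$ have the same smoothings, so both graphs or neither are admissible.

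Write $TW_\Gamma=\R\,\partial_{r_e}\oplus T$, so that $T$ orients the face $\partial_eW_\Gamma$. The directions of $\partial_{r_e}$ and $\R_e$ are opposite. Thus~\eqref{eq:or} gives
\begin{equation}\label{eq:sign}
TW_{\Gamma'}=(-1)^{n+1}N_e\oplus T.
\end{equation}
By Proposition~\ref{pr:bd}(1),
\[
\int_{W_{\Gamma'}}\delta\wedge\xi_\Gamma=(-1)^{n+1}\int_{\partial_eW_\Gamma}\xi_\Gamma.
\]
Since $\dim W_{\Gamma'}=\dim W_\Gamma+n-1$, the face cancels the term $\delta$ of~\eqref{eq:dP} in~\eqref{eq:stokes}. In the same way, collapsed circles of weight one cancel the terms $d\zeta=\delta_L$.

\emph{Step 2: Soft points of weight one.}
The remaining terms of $d\xi_{\Gamma'}$ come from $-\vt_1-(-1)^n\vt_2$. Reversing an edge changes the orientation by $(-1)^n$. So there is one term for each directed propagator edge $e$ of $\Gamma'$, obtained by replacing $P$ with $-\vt_1$.

Let $\Gamma''$ be the graph in which $e$ is a unit edge, with soft end $z$. By Proposition~\ref{pr:bd}(2) and~\eqref{eq:orU}, the face $r_z=1$ of $W_{\Gamma''}$ is $W_{\Gamma'}$, with $\vt_1$ in place of $P$. Since $\dim W_{\Gamma''}=\dim W_{\Gamma'}+1$, the two terms cancel when both graphs are admissible.

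Suppose only one is admissible. Let $K_1,K_2$ be the clusters of $\Gamma''$ that contain the first and second ends of $e$. They combine into one cluster $K$ of $\Gamma'$, and either $K_2$ or $K$ is null. The unmatched term has a factor coming from $K_2$, in which $z$ is ordinary and carries $1$. If $K_2$ is null, this factor is as in Lemma~\ref{lm:null}(1). If $K$ is null and $K_1=K_2$, it is as in Lemma~\ref{lm:null}(2). If $K$ is null and $K_1\ne K_2$, then one of $K_1,K_2$ is an annulus and the other is a disk. Both have degree zero, since both have zero energy. The factor is then as in Lemma~\ref{lm:null}(1) or~(3). So the unmatched term vanishes.

\emph{Step 3: Soft points of weight zero.}
By Proposition~\ref{pr:forget}, only two kinds of vertex contribute. A constant disk with $z$ and one bulk point gives the factor $\int_L\gamma_j$, which is zero. A constant disk with $z$ and two ordinary points gives the kernel $\delta$, which composes whatever is attached at those points. Each of them carries $\vt$ or an end of a propagator edge. They are not the two ends of one edge, since that would be a null cluster. So the term contains $\vt\wedge\vt$, $H(\vt)$ or $H\circ H$, and vanishes by~\eqref{eq:side}.
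\end{proof}

\subsection{Axioms}
\begin{proof}[Proof of Theorem~\ref{thm:ax}]
The degree axiom is the condition $\dim W_\Gamma=\deg\xi_\Gamma$. Symmetry holds because bulk points do not occur in~\eqref{eq:main}. The proof of Theorem~\ref{thm:inv} allows $\omega$ to vary, which gives deformation invariance.

For the other two axioms, let $w$ be the last bulk point. We again ignore curves with unselected nodes, and let $\Sigma_w$ be the component that contains $w$. If $\Sigma_w$ has degree zero, then it has a special boundary point, because $\beta\ne0$.

\emph{Divisor.}
If $\Sigma_w$ has degree zero, it maps near $L$, where $\gamma_l=0$. Otherwise, forgetting $w$ changes neither the equation nor admissibility. It exhibits the solution space as a bundle with fiber $\Sigma_w$ over the solution space of a graph with $l-1$ bulk points. We may compute with a partition of unity pulled back from the base, since continuity suffices for this purpose. Integration over the fiber gives the pairing of $A_l$ with the degree of $\Sigma_w$. The sum over all components is $\int_\beta A_l$.

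\emph{Unit.}
Let $\gamma_l=1$. Moving $w$ does not change $\nu$ or the other evaluation maps. As in Proposition~\ref{pr:forget}, the integrand vanishes unless every motion of $w$ is induced by reparameterization. This happens only when $\Sigma_w$ is a constant disk whose special points are $w$ and one boundary point $y$. If $y$ is soft, we get the factor $\int_L1=0$. If $y$ lies on a propagator edge, we get $H(1)=0$. Two kinds of term remain.

In the first, $y$ is a selected node, of weight $r$. The other branch of the node is a kept point when $r>t$. When $r<t$, the disk is contracted and leaves no marked point. So the other branch enters~\eqref{eq:main} exactly as a soft point of weight $r$.

In the second, $y$ is the ordinary end of a unit edge. The vertex $\Sigma_w$ contributes $\int_L\vt=1$, and leaves a soft point on the rest of the graph.

Thus the two kinds of term are in bijection and are equal up to sign. The bijection preserves admissibility. Write the orientation in the first as $\R\,\partial_r\oplus T$. By~\eqref{eq:sign} and~\eqref{eq:orU}, the orientation in the second is
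\[
(-1)^{n+1}\,\R\,\partial_r\oplus N_e\oplus T=-N_e\oplus\R\,\partial_r\oplus T.
\]
Here $N_e$ is the oriented tangent space to the factor $L$ that parameterizes $\Sigma_w$. So the terms cancel.
\end{proof}

\subsection{Comparison with the disk invariants}
We recall what is needed from~\cite[Sections~1.2 and~2]{ST2}, with $n$ odd. Let $\gamma=\sum t_j\gamma_j$. For $b$ of degree one, write $\m(e^b)=\sum_k\m^\gamma_k(b^{\otimes k})$. The superpotential has the form
\[
\widehat\Omega(b)=\frac12\int_Ldb\wedge b+\mathcal V(b),
\]
where $\mathcal V$ is the generating series of the integrals of $b$ and $\gamma$ over the moduli spaces of disks. Its differential is given by pairing with $\m(e^b)$. The top degree property gives $\int_L\m(e^b)=0$. The deformed differential $\m_1^b$ annihilates $\m(e^b)$ and $1$, and $\m_1^b-d$ raises the valuation. Finally, if $\m(e^b)=c\cdot1$ and $\int_Lb=s$, then the invariants $\ogw^{ST}_{\beta,k}$ with $k\ge1$ are the derivatives at the origin of the coefficient of $T^\beta$ in $\widehat\Omega(b)$.

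\begin{proof}[Proof of Theorem~\ref{thm:disk}]
All relevant graphs are trees of disks. Multiply the cutoffs of a system of data by $\tau$. By hypothesis, equation~\eqref{eq:main} is regular for all $\tau\in[0,1]$, and evaluation at any one boundary point is a submersion. For trees this suffices to define all integrals and fiber products, by pushing forward from the leaves. So the proof of Theorem~\ref{thm:inv} applies, and we may compute at $\tau=0$, without perturbation.

There the equation is independent of the weights, so collars and unit edges contribute zero. What remains is a sum over trees, with unperturbed moduli spaces at the vertices and $P$ on the edges. Orient these moduli spaces by the signs with which they enter $\mathcal V$. This differs from our convention by a sign that depends only on $n$ and the number of boundary points. The signs in the $A_\infty$ relations~\cite{ST1} are obtained face by face from~\cite[Proposition~8.3.3]{FOOO}, and for these orientations they amount to~\eqref{eq:sign}. Moreover, for odd forms $\psi,\psi'$, equation~\eqref{eq:dP} gives
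\[
\int_{L\times L}P\wedge d\psi_1\wedge d\psi'_2=-\int_L\psi\wedge d\psi'.
\]
Thus $-P$ inverts the quadratic part of $\widehat\Omega$ on the image of $H$. So our sum is the tree expansion of the critical value of $\widehat\Omega$ on $s\vt+\operatorname{Im}H$. The critical point is the solution of
\[
b=s\vt-H\big(\m(e^b)-db\big).
\]

We check that $b$ is a point-like bounding chain. Clearly $\int_Lb=s$. Put $\Phi=\m(e^b)$. By~\eqref{eq:side} we have $Hdb=b-s\vt$, so $H\Phi=0$. Since $\int_L\Phi=0$, we have $\pi\Phi=c\cdot1$ for some $c$. Therefore
\[
\Phi-c\cdot1=Hd\Phi=-H(\m_1^b-d)(\Phi-c\cdot1).
\]
The operator on the right raises the valuation, so $\Phi=c\cdot1$. Hence the coefficient of $T^\beta s^k/k!$ in $\widehat\Omega(b)$ generates the invariants $\ogw^{ST}_{\beta,k}$. In the tree expansion, this coefficient is a sum over the $(k-1)!$ cyclic orders of the external points, each of which gives $\pm\ogw_{0,\beta,(k)}$.
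\end{proof}

\subsection{Comparison with closed invariants}
\begin{proof}[Proof of Theorem~\ref{thm:closed}]
We may assume the degree condition holds, since otherwise both sides vanish. Consider the type of genus $g$ and degree $\beta$ with one unmarked boundary circle and $l+1$ bulk points. Place $\gamma_1,\ldots,\gamma_l$ at the first $l$ of them, and a closed form representing $\eta$ at the last. Let $B$ be a point, and form the sum~\eqref{eq:stokes} over the admissible graphs of this type that have no punctures. There is only one boundary circle, so Section~\ref{ss:or} applies. We have $\dim W_\Gamma=\deg\xi_\Gamma+1$. We repeat the three steps in the proof of Theorem~\ref{thm:inv}.

In Step~1, the face with a collapsed circle is no longer cancelled. It occurs only for the graph without edges, because an unmarked circle on a vertex is then the entire boundary. By Proposition~\ref{pr:bd}(1), it is the virtual cycle of closed curves of genus $g$ with one point constrained to $L$. Pinching reduces the comparison of orientations to the case of disks. There the sign is $(-1)^{w_\s(\hat\beta)}$ times a sign that depends only on $n$; see~\cite[Lemma~2.12]{ST1}. So this face gives the sum of closed invariants in the statement.

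In Step~2, the form $\eta$ may lie on a cluster of degree zero, which raises the degrees in Lemma~\ref{lm:null} by $n$. In cases (1) and~(2) the degree remains odd, so the factor still vanishes. In case~(3), the cluster $K_1$ is an annulus of degree zero with one ordinary point, carrying $\vt$. Its push-forward has degree $n-1-2m$ or $2n-1-2m$. This is odd, so the term vanishes as well.

In Step~3, one new contribution appears. It comes from the constant disk $v_0$ with a soft point $z$ and the last bulk point, whose face $r_z=0$ gives $\int_L\eta=1$. Remove $v_0$ and its unit edge, and declare the ordinary end of that edge to be external. This is a bijection from the graphs $\Gamma''$ containing $v_0$ to the graphs $\Gamma$ that define $\ogw_{g,\beta,(1)}$. It preserves automorphisms and admissibility.

Put the unit edge last in the order. Rules~\eqref{eq:or} and~\eqref{eq:orU} commute with taking a product on the right. So $W_{\Gamma''}=\epsilon\,W_\Gamma\times W_{v_0}$, where $\epsilon$ is the sign for $\Gamma$ without edges. By pinching, $\epsilon$ depends only on $n$. The boundary orientation of $W_\Gamma\times\partial W_{v_0}$ contributes $(-1)^{\dim W_\Gamma}$, which cancels the dependence on $\Gamma$ of the sign in~\eqref{eq:stokes}. Hence these terms add up to $\pm\ogw_{g,\beta,(1)}(A_1,\ldots,A_l)$, and the theorem follows.
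\end{proof}

\end{document}
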